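\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\bk}{\mathbf k}

\title[An eigenvalue on every covering]{A metric on a closed manifold that makes an eigenvalue appear on every covering}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Every closed manifold of dimension at least three with infinite fundamental group carries a smooth metric whose Laplacian has the $L^2$-eigenvalue $1$ on every covering space, with multiplicity at least the number of sheets. In particular, no topological condition excludes eigenvalues on the universal covering.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed connected Riemannian manifold of dimension $d$ with infinite fundamental group $\Gamma$, and let $X$ be its universal covering. The Laplacian of $X$ commutes with $\Gamma$, so its $L^2$-eigenvalues, if there are any, lie in the essential spectrum. The study of such eigenvalues goes back to Kobayashi, Ono and Sunada \cite{KOS}. The problem treated here is whether the topology of $M$ can exclude them for all smooth metrics. We shall show that for $d\ge3$ it never does.

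We first review the earlier work. Most of it concerns $\Gamma={\bf Z}^d$ and rests on Floquet theory. There are no eigenvalues for a flat metric with a periodic potential \cite{T}, in dimension two \cite{Mo}, under a reflection symmetry \cite{Fr}, or for certain conformal products \cite{KU}. The expectation that smoothness alone suffices is recorded in \cite[Conjecture 6.13]{Ku}, and a generic version is proved in \cite{Gen}. The example of Filonov \cite{Fi} has coefficients that are not Lipschitz, and depends on the failure of unique continuation.

Our concern is with general groups, where Floquet theory is not available. Here absence of eigenvalues is known under curvature conditions \cite{DG} and, in a discrete setting, for regular hyperbolic tilings \cite{Na}. The examples with eigenvalues that we have found in the literature, such as Landau levels on bundles (see \cite{KOS}) and discrete series, need a continuous symmetry. They say nothing about a prescribed manifold, for instance a closed hyperbolic $3$-manifold or a manifold whose fundamental group has no finite quotients. Colin de Verdi\`ere \cite{CdV} obtained any finite multiplicity on any closed manifold with $d\ge3$, but with a metric depending on the multiplicity.

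Our results are the following.

\begin{thm}
Let $(M,g_0)$ be a closed connected Riemannian manifold of dimension $d\ge3$ with infinite fundamental group $\Gamma$. There exist a smooth metric $g$, as close to $g_0$ in $C^0$ as we please, and real functions $V\in C^\infty(M)$ and $w\in C^\infty(X)$ such that
\[
 -\Delta_g w+Vw=0\qquad\text{on }X.
\]
Moreover, for some $x_*\in X$ and $C,c>0$,
\begin{equation}\label{main}
 |w(x)|\le C\exp\bigl(-c\,e^{c\,{\rm dist}(x,x_*)}\bigr),\qquad
 \sum_{i\in\Gamma\setminus\{1\}}|w(ix_*)|<\tfrac12|w(x_*)| .
\end{equation}
\end{thm}

\begin{thm}
In the situation of Theorem $1.1$, there is a smooth metric $\widetilde g$ on $M$, conformal to $g$, with the following properties.
\begin{enumerate}[$(1)$]
\item On every connected covering of $M$, finite or infinite, $1$ is an $L^2$-eigenvalue of $-\Delta_{\widetilde g}$ with multiplicity at least the number of sheets.
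\item On every flat unitary bundle of rank $k$ over $M$, $1$ is an eigenvalue of the twisted Laplacian with multiplicity at least $k$.
\end{enumerate}
\end{thm}

Thus one fixed metric makes a multiplicity grow linearly with the volume along every tower of finite coverings.

Our use of weights is related to the method of Kumura \cite{K}, who follows Kato, Eidus, Roze and Mochizuki. He multiplies a solution by an exponential weight and combines two integral identities, whose sign is governed by the Hessian of the weight. Convexity on a whole end then forces a rapidly decaying solution to vanish. We arrange that the convexity holds only near a fine $\Gamma$-invariant graph. There analogous identities, read by duality, let us solve the equation in weighted spaces whatever the potential is. Elsewhere the failure of convexity supplies rapidly decaying approximate solutions. Their errors are moved to the graph and absorbed into the potential. The main difficulty is that one potential must serve exponentially many translates of $w$ at once.

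Several ideas are borrowed. Proposition 3.1 is a Carleman estimate of H\"ormander \cite{H}, and the approximate solutions are those of \cite{H,Sj}. Absorbing errors into a potential is familiar from non-uniqueness constructions \cite{Al}. Doubly exponential decay for non-periodic coefficients was obtained in \cite{KLP}. Proposition 3.4 follows the iteration of Lebeau and Robbiano \cite{LR}. Section 4 is in the spirit of Nash's corrugations \cite{N} and of closure theorems in homogenization \cite{CS}.

\section{The metric and the weight functions}

For a function $\phi$ with $d\phi\ne0$, put $\nu=\nabla\phi/|\nabla\phi|$ and
\[
 \cQ_\phi(\xi)=(\nabla d\phi)(\nu,\nu)+(\nabla d\phi)(\xi,\xi)\qquad(|\xi|=1,\ \xi\perp\nu).
\]
We may assume that $M$ and $g_0$ are real analytic. We enlarge $M$ by a factor $S$, which will be chosen last. Distances, balls $B(x,s)$ and normal coordinates $y$ refer to $S^2g_0$. Gradients, Hessians, integrals and $L=-\Delta_g$ refer to the metric $g$ of the next lemma.

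\begin{lem}
For every small $\varepsilon_0>0$ there are $c>0$ and analytic metrics $g=S^2(g_0+O(\varepsilon_0))$, with analytic bounds in normal coordinates independent of $S$, such that the following holds. Given $A_0$, let $S$ be large. Then for each $z\in M$ and each unit covector $\omega$ at $z$ there is a function $\phi$ on $\{|y|\le A_0\}$ such that $\|\phi-\omega\cdot y\|_{C^4}\le\frac14$ and $\min_\xi\cQ_\phi(\xi)\le-c$ at every point.
\end{lem}

\begin{proof}
First consider on ${\bf R}^d$ the metric $I+\varepsilon_0\sum_jb_j\sin(k_j\cdot y+c_j)$. Here the $b_j$ are constant symmetric forms, and the $|k_j|$ are positive and distinct. For $\phi=\omega\cdot y+\varepsilon_0\chi$, linearizing the Christoffel symbols gives $\cQ_\phi=\varepsilon_0q_\chi+O(\varepsilon_0^2)$, where for unit $\xi\perp\omega$
\begin{gather*}
 q_\chi(\xi)=(\partial_\xi^2+\partial_\omega^2)\chi+\sum_jp_j(\xi)\cos(k_j\cdot y+c_j),\\
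 p_j(\xi)=-(k_j\cdot\xi)b_j(\xi,\omega)+\tfrac12(k_j\cdot\omega)\bigl(b_j(\xi,\xi)-b_j(\omega,\omega)\bigr).
\end{gather*}
Suppose that
\begin{equation}\label{nontriv}
 \text{some $p_j$ is not a multiple of }(k_j\cdot\xi)^2+(k_j\cdot\omega)^2 .
\end{equation}
The mean $L_\omega$ of $\partial_\xi^2+\partial_\omega^2$ over $\xi$ is elliptic. Hence there is a combination $\chi_0$ of the cosines such that $q_{\chi_0}$ has mean zero in $\xi$ for every $y$. Let $m(y)$ be the mean of $q_{\chi_0}^2$ in $\xi$. It is a trigonometric polynomial, and its constant term $\overline m$ is positive by \eqref{nontriv}.

Solve $L_\omega\chi_1=m-\overline m$ in trigonometric polynomials, and put $\chi=\chi_0+s\chi_1$. Where $m\le\overline m/2$, the mean of $q_\chi$ is at most $-s\overline m/2$. Where $m\ge\overline m/2$, the minimum of $q_{\chi_0}$ is below a negative constant, and so is that of $q_\chi$ if $s>0$ is small. This proves the assertion for the model when $\varepsilon_0$ is small.

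Now let $(z,\omega)$ be given on $M$. Take an analytic function $\theta$ with $d\theta(z)\cdot\omega\ne0$. Take a smooth tensor $b$, supported where $d\theta\neq0$, such that \eqref{nontriv} holds for $(d\theta(z),b(z))$. This is possible because $d\ge3$: let $b(\omega,\cdot)=0$, and choose $b|_{\omega^\perp}$ outside one line in the space of quadratic forms.

The condition is open in $(z,\omega)$ and is unchanged by scaling $\theta$. So finitely many pairs $(\theta_j,b_j)$ serve all $(z,\omega)$, and we can make the ranges of the $|d\theta_j|$ on $\supp b_j$ disjoint. All constants above are then uniform in $(z,\omega)$. Put
\[
 g=S^2\Bigl(g_0+\varepsilon_0\sum_j\widetilde b_j\sin S\theta_j\Bigr),
\]
where $\widetilde b_j$ is an analytic approximation of $b_j$. On $\{|y|\le A_0\}$ this metric is as close in $C^1$ to the model as we wish, if the approximation is good and $S$ is large.
\end{proof}

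For small $\ell>0$, take a maximal $\ell$-separated set in $M$ and join its points at distance at most $3\ell$ by geodesic segments. Let $K_a$ be the closed $a$-neighborhood of this graph, in $M$ or in $X$. Every curve can be followed within distance $C\ell$ by a path in the graph.

\begin{lem}
Given $\kappa,C_\psi>0$, there is $\theta_0>0$ such that for small $\ell$ and $a_0=\theta_0\ell$ there is $\psi\in C^\infty(M)$ with the following properties. We have $|\psi|+|d\psi|\le C\ell$ and $\nabla d\psi\le\kappa g$. On $K_{3a_0}$ the trace of $\nabla d\psi$ on every $2$-plane is at most $-C_\psi$. The $C^4$ norm of $\psi$ is bounded independently of $S$.
\end{lem}

\begin{proof}
Let $\kappa'$ be a small multiple of $\kappa$. For small $\theta_0$ there is a nonincreasing function $h\ge0$ on $[0,\infty)$, supported in $[0,1]$, with $h,|h'|,h''\le\kappa'$ and $h(s)=h(0)-2(C_\psi+\kappa)s^2$ for $s\le4\theta_0$.

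For each edge use normal coordinates $(y_1,y')$ at an endpoint, with the edge on the first axis. Take the function $\ell^2\chi(y_1/\ell)h(|y'|/\ell)$, where $\chi$ is a cutoff equal to $1$ on $[-4,4]$. Let $\psi$ be the sum of these functions. Their supports have bounded overlap, and each has Hessian at most $C\kappa'+C\ell$. Near its edge, each has Hessian at most $-3(C_\psi+\kappa)$ on a hyperplane. Every $2$-plane meets that hyperplane in a line.
\end{proof}

Fix $o\in X$ and let $r={\rm dist}(o,\cdot)$. With constants $\lambda,t_0$ large and $\beta$ small, put
\[
 t=t_0+\beta r,\qquad E_s=\{t\le s\},\qquad
 \tau_n=\exp\bigl(\lambda t+99\lambda(t-n-\tfrac1{10})_+\bigr).
\]
Let $F_n$ be the function of $r$ with $dF_n/dr=\tau_n$ that equals $\tau_n/(\lambda\beta)$ on $E_n$. Here $n$ is a large integer or $\infty$.

\begin{prop}
If $\lambda\beta$ and $\ell$ are small and $S$ is large, there are a constant $r_*$ and locally Lipschitz functions $\Phi_n$ and $\Phi=\Phi_\infty$ on $X$ with the following properties.
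\begin{enumerate}[$(1)$]
\item $F_n\le\Phi_n\le2F_n$ and $|\nabla\Phi_n|\le C\tau_n$. Also $\Phi_n\ge\Phi$, with equality on $E_n$.
\item If $r(x)\ge r_*$, then $\Phi_n\le\Phi_n(x)+\tau_n(x)\varphi$ on $B(x,1)$, where $\varphi$ is smooth, $\varphi(x)=0$ and $c\le|d\varphi|\le C$.
\item There is a quadratic polynomial $\Theta$ in $y$, with coefficients bounded by $C$, such that $\Theta(x)=0$, $\varphi\le\Theta$ on $B(x,c)$, and $\min_\xi\cQ_\Theta(\xi)\le-c$ at $x$.
\item $\max_\xi\cQ_\varphi(\xi)\le-1$ on $B(x,1)\cap K_{3a_0}$.
\end{enumerate}
The constants $c,C,r_*,\theta_0$ do not depend on $\ell,t_0,S,n,x$. The $C^4$ norm of $\varphi$ is bounded in terms of $\ell$.
\end{prop}

\begin{proof}
Take $\kappa$ small, $A_0=4\kappa^{-1/2}+2$, and $\psi$ as in Lemma 2.2 with $C_\psi$ large. Let $z$ run over the points with $r(z)\ge r_0$ of a maximal $1$-separated subset of $X$. Let $\omega_z$ be the direction at $z$ of a minimizing geodesic from $o$.

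Apply the triangle inequality at the point of this geodesic at distance $r_0$ from $z$. It gives $r\le r(z)+\omega_z\cdot y+\frac12$ for $|y|\le A_0$, if $r_0$ and then $S$ are large. Hence, for small $\lambda\beta$, the function $G_n=F_n+2A_0\tau_n$ satisfies
\[
 G_n\le G_n(z)+\tau_n(z)(\omega_z\cdot y+1)\qquad\text{on }B(z,A_0).
\]
With $\phi_z$ from Lemma 2.1, define on this ball
\[
 \Phi_{n,z}=F_n(z)+\tau_n(z)\bigl(2A_0+\phi_z+\kappa|y|^2+\psi\bigr).
\]
Then $\Phi_{n,z}\ge G_n+\tau_n(z)(\kappa|y|^2-2)$, while $\Phi_{n,z}\le G_n+5\tau_n(z)$ for $|y|\le1$. So for $r\ge r_0+A_0$ the function $\min_z\Phi_{n,z}$ is $G_n+O(\tau_n)$, and the minimum is attained only with $|y|<A_0-2$.

Let $\Phi_n$ be this minimum, joined to $G_n$ by a fixed cutoff across $r_0+A_0\le r\le r_0+A_0+1$. Put $r_*=r_0+A_0+3$. The bracket in $\Phi_{n,z}$ is nonnegative, which gives $\Phi_n\ge\Phi$. The rest of (1) is clear.

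Define $\varphi$ by a piece $\Phi_{n,z}$ that attains the minimum at $x$. The term $\kappa|y|^2+\psi$ changes the gradient of $\phi_z$ by $O(\sqrt\kappa+\ell)$ and raises its Hessian by at most $C\kappa$. Thus (2) and (3) follow from Lemma 2.1 and Taylor's formula, and (4) follows from Lemma 2.2.
\end{proof}

\section{Analytic propositions}

Let $A\ge0$ be a function and $\mu\ge1$. We write \emph{$f\prec A$ at frequency $\mu$} if, in normal coordinates at each point $x$,
\[
 |\partial^\alpha f(x)|\le A(x)\,\mu^{|\alpha|}(|\alpha|!)^2\qquad\text{for all }\alpha .
\]
We shall use the following standard facts about this Gevrey class.
\begin{itemize}
\item Under products, bounds multiply and frequencies add.
\item A derivative of order $k$ is $\prec A(C\mu)^k(k!)^2$ at frequency $C\mu$.
\item Let $f\prec1$, and let $F$ be holomorphic and bounded by $A$ within distance $s\le1$ of the range of $f$. Then $F(f)\prec A$ at frequency $C\mu/s$.
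\item Cutoffs with a transition layer of width $s$ can be taken $\prec1$ at frequency $C/s$. We always take them so.
\end{itemize}

Write $H=L+V$. Rescaling the interior Gevrey estimates \cite[Chapter 8]{LM} gives one more rule. Suppose that on $B(x,1/\mu)$ we have $V\prec C$ and $Hu\prec A$ at frequency $\mu$, with $A$ constant, and that the root mean square of $u$ is at most $A$. Then $u\prec CA$ at frequency $C\mu$ on $B(x,1/2\mu)$.

\begin{prop}
Let $U$ be an open subset of a unit ball. Assume on $U$ that $|V|\le C$, $\|\varphi\|_{C^4}\le C$, $|d\varphi|\ge c$ and $\max_\xi\cQ_\varphi\le-2c$. For large $\tau$ and every $f\in L^2(U)$, the equation $Hv=f$ has a solution on $U$ with
\[
 \|e^{\tau\varphi}v\|_{L^2(U)}\le C'\tau^{-3/2}\|e^{\tau\varphi}f\|_{L^2(U)} .
\]
\end{prop}

\begin{proof}
Put $\phi=-\varphi$. Then $e^{\tau\phi}\Delta e^{-\tau\phi}=P_1+P_2$, where $P_1=\Delta+\tau^2|\nabla\phi|^2$ and $P_2=-\tau(2\nabla\phi\cdot\nabla+\Delta\phi)$. For real $z\in C_0^\infty(U)$ and a function $m$, integration by parts gives the counterparts of \cite[Propositions 3.2 and 3.1]{K}:
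\begin{align*}
 2(P_1z,P_2z)&=\int\Bigl\{4\tau(\nabla d\phi)(\nabla z,\nabla z)+4\tau^3(\nabla d\phi)(\nabla\phi,\nabla\phi)z^2-\tau(\Delta^2\phi)z^2\Bigr\},\\
 (P_1z,mz)&=\int\Bigl\{-m|\nabla z|^2+\tau^2m|\nabla\phi|^2z^2+\tfrac12(\Delta m)z^2\Bigr\}.
\end{align*}
Take $m=(\nabla d\phi)(\nu,\nu)-c$. Then $\nabla d\phi+mg\ge cg$ on $\nu^\perp$, and hence $\nabla d\phi+mg+C\,d\phi\otimes d\phi\ge0$. It follows that
\[
 2(P_1z,P_2z)\ge4\tau(P_1z,mz)+c'\tau^3\|z\|^2-C\tau^{-1}\|P_2z\|^2-C\tau\|z\|^2 .
\]
Since $4\tau|(P_1z,mz)|\le\|P_1z\|^2+C\tau^2\|z\|^2$, we obtain $\tau^3\|z\|^2\le C\|(P_1+P_2)z\|^2$. A bounded potential is absorbed for large $\tau$. The Hahn--Banach theorem finishes the proof.
\end{proof}

The next proposition is the doubling inequality of Garofalo and Lin \cite{GL}.

\begin{prop}
Let $Hu=0$ on $B(x,4\rho)$, where $\rho$ is small and $\rho^2|V|\le1$. Write $\|u\|_s$ for the $L^2$ norm on $B(x,s)$. If $\|u\|_{4\rho}\le e^{m}\|u\|_\rho$ with $m\ge1$, then $\|u\|_{2s}\le e^{Cm}\|u\|_s$ for all $s\le\rho$. The constant depends only on the bounds for $g$.
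\end{prop}

If only $|Hu|\le\eta$, we apply this after subtracting the solution of a Dirichlet problem, which is $O(\eta)$.

\begin{prop}
Let $x,\varphi$ be as in Proposition $2.1$ and $\tau=\tau_n(x)$. Let $V_0$ be a real polynomial in $y$ of degree at most $d$ with bounded coefficients. For each $\xi$ in an arc of length $c$ of unit covectors orthogonal to $d\varphi(x)$, there is a complex function $u$, supported in $B(x,\frac12)$, such that at frequency $C\tau$
\begin{gather}
 u\prec Ce^{-\Phi_n(x)-\tau\varphi-c\tau|y|^2},\qquad (L+V_0)u\prec Ce^{-\Phi_n-c_0\tau},\notag\\
 u=e^{-\Phi_n(x)-\tau\zeta\cdot y}\bigl(1+O(|y|+\tau|y|^2)\bigr)\qquad(\tau|y|^2\le1),\label{plane}
\end{gather}
where $\zeta=d\varphi(x)+\sqrt{-1}\,|d\varphi(x)|\xi$.

There are $d-1$ further functions satisfying the first two bounds. The $1$-jets at $x$ of the real and imaginary parts of all $d$ functions, multiplied by $e^{\Phi_n(x)}$, span ${\bf R}^{d+1}$ with least singular value at least $c/\tau$. For $V_0=0$, the constant $c_0>0$ is independent of $\ell$.
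\end{prop}

\begin{proof}
Choose an arc on which $\cQ_\Theta(\xi)\le-c/2$. At $x$, the form $A=\nabla d\Theta-\frac12\cQ_\Theta(\xi)g$ satisfies $A(\nu,\nu)+A(\xi,\xi)=0$. This is exactly the condition for a real symmetric form $A'$ with $A'\xi=A\nu$ and $A'\nu=-A\xi$ to exist. Then $A+\sqrt{-1}A'$ annihilates $\zeta$.

Apply the Cauchy--Kovalevskaya theorem on the complex hyperplane $\Pi=\{d\varphi(x)\cdot y=0\}$. It gives a holomorphic solution of $g(d\theta,d\theta)=0$ with value $0$, differential $\zeta$ and Hessian $A+\sqrt{-1}A'$ at $x$. On a ball of fixed radius, ${\rm Re}\,\theta\ge\Theta+c|y|^2$.

Solve the transport equations
\[
 (2\nabla\theta\cdot\nabla+\Delta\theta)u_j=(\Delta-V_0)u_{j-1},\qquad u_{-1}=0,
\]
with $u_0=1$ and $u_j=0$ $(j\ge1)$ on $\Pi$. After straightening $\nabla\theta$, induction shows that $u_j$ is majorized by $C^{j+1}j!\,(c-\sum y_k)^{-j-1}$. Hence $e^{-\Phi_n(x)-\tau\theta}\sum_{j\le c\tau}\tau^{-j}u_j$, multiplied by a fixed cutoff, has the stated properties. The derivative bounds follow from Cauchy's estimates at scale $1/\tau$.

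For the further functions prescribe $u_0=v\cdot y$ on $\Pi$, where $v$ runs over an orthonormal basis of $\nu^\perp$. The amplitude then vanishes at $x$ and has gradient $v-\sqrt{-1}(v\cdot\xi)\nu+O(1/\tau)$ there. The real and imaginary parts of these vectors span ${\bf R}^d$.
\end{proof}

We call these functions \emph{beams}. From now on $c_0$ is the constant for $V_0=0$, and we assume $c_0\le1$. Let $d_n$ be the distance with line element $\tau_n\,ds$.

\begin{prop}
Given $m_0\ge1$, let $\ell$ be small and then $t_0$ large. Let $f\prec e^{-\Phi_n}$ at frequency $\mu\ge1/\ell$, with support in a compact set $Z$, and put $\tau_Z=\max_Z\tau_n$. Then there is a function $u$ on $X$ with $Lu=f$ outside $K_{a_0}$ and
\[
 u\prec C\exp\bigl(-\Phi_n+c_0\tau_Z/10-m_0d_n(\cdot,Z)\bigr)\quad\text{at frequency }C\mu .
\]
\end{prop}

\begin{proof}
We begin with a local statement. Take balls $B_s$ centered at a vertex of the graph, and rescale by $\ell$. Let $f\prec1$ be supported in $B_2$. For $s\ge1$ and $v$ harmonic in $B_3$, the three-ball inequality gives
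\[
 \|v\|_{L^2(B_2)}\le e^{Cs}\|v\|_{L^2(B_{\theta_0/2})}+e^{-s}\|v\|_{L^2(B_3)} .
\]
By duality there are $f_1\in L^2(B_{\theta_0/2})$ and $f_2\in L^2(B_3)$, of norms at most $Ce^{Cs}$ and $Ce^{-s}$, such that $f-f_1-f_2$ is orthogonal to all such $v$.

Let $\mathcal G$ be the Dirichlet Green operator of $B_6$. Then $\mathcal G(f-f_1)=\mathcal Gf_2$ outside $B_3$. Multiply $\mathcal G(f-f_1)$ by a cutoff that equals $1$ on $B_4\setminus B_{\theta_0}$ and is supported in $B_5\setminus B_{2\theta_0/3}$. We get $u\prec Ce^{Cs}$ with $Lu=f-f^\sharp$ outside $B_{\theta_0}$. The remainder is supported in $B_5$, and $f^\sharp\prec Ce^{-s}$ at a frequency independent of $f$. None of the constants depends on $\ell$.

Now put $\vartheta=\Phi_n+2m_0d_n(\cdot,Z)$, so that $|\nabla\vartheta|\le Cm_0\tau_n$. Decompose a function $f\prec e^{-\vartheta}$ by a partition of unity. Apply the local statement with $s=C'm_0\ell\tau_n$, evaluated at each vertex. If $C'$ is large and $\ell\tau_n\ge1$, the sum of the remainders is $\prec\frac12e^{-\vartheta}$ at frequency $C/\ell$. Iterating and summing gives $u\prec C\exp(-\vartheta+Cm_0\ell\tau_n)$.

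Finally, $|\nabla\tau_n|\le\tau_n/2$ implies $\tau_n\le\tau_Z+d_n(\cdot,Z)$. It remains to take $Cm_0\ell\le c_0/10$.
\end{proof}

\section{Replacing a differential operator by a potential}

In this section we show that an oscillating potential can imitate any very small symmetric differential operator.

\begin{prop}
There is $C_0\ge2$ such that the following holds for large integers $p$ and $\log\Lambda\ge p^{C_0}$. Put $h=1/\Lambda$ and let $\eta\le h$. Assume that $M$ is covered by $p$ unit balls. Let $B$ be a real symmetric differential operator on $M$, written locally as $h^2B=\sum_{|\alpha|<p}b_\alpha(h\partial)^\alpha$. Assume that $V\prec C$ and $b_\alpha\prec\eta^2$ at frequency $\Lambda^{1/10}$.

Then there are a real function $W$ and a real differential operator $\mathcal T$ on $M$, supported within distance $\Lambda^{-1/20}$ of $\supp B$, with the following property. If $u\prec A$ and $(H+B)u\prec A'$ on $X$ at frequency $\Lambda^{1/10}$, then at frequency $\Lambda^2$
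\[
 W\prec\Lambda^3\eta,\qquad \mathcal Tu\prec\Lambda\eta A,\qquad
 (H+W)(u+\mathcal Tu)\prec\Lambda^3\bigl(A'+\Lambda^{-p/2}A\bigr).
\]
\end{prop}

\begin{proof}
We write $\Xi$ for any quantity bounded by $\exp(p^C)$, with $C$ independent of $C_0$. By the choice of $C_0$, all of them are at most $\Lambda^{1/100}$.

Consider operators $\sum c_\alpha(h\partial)^\alpha$ of order at most $p^C$ whose coefficients have frequency $\Xi\Lambda^{1/10}$. Such an operator belongs to $\mathcal O(a)$ if $c_\alpha\prec\Xi a$, and to $\mathcal N$ if $c_\alpha\prec\Xi\Lambda^{-(p-|\alpha|)_+/2}$. Each $h\partial$ that falls on a coefficient, or on $u$, gains a factor $\Lambda^{-3/4}$. Consequently, symbols in $z=h\partial$ multiply up to a relative error $\Xi\Lambda^{-3/4}$. Also $\mathcal N$ is stable under adjoints and under products with $\mathcal O(1)$, and it maps $u$ to a function $\prec\Xi\Lambda^{-p/2}A$.

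\smallskip
\emph{The effective operator.}
An integer $Q\le\Xi$ will be fixed below. To each index $j\le p^2$ we attach one of the $p$ balls, doubled in size, with coordinates $y^j$. Each ball is used $p$ times. Put $\sigma_j=(pQ^2)^j$.

A \emph{mode} is a family $\bk=(k_j)$ of vectors in ${\bf Z}^d$. Its phase $\theta_\bk=\sum\sigma_jk_j\cdot y^j$ is defined on the intersection of the balls with $k_j\ne0$. The mode is \emph{basic} if exactly one $k_j$ is nonzero and $|k_j|\le3Q$. For a nonzero sum of at most $p+1$ basic modes, the last nonzero entry dominates, so $1\le|d\theta_\bk|\le\Xi$. For these modes write
\[
 e^{-\sqrt{-1}\theta_\bk/h}\,h^2H\,e^{\sqrt{-1}\theta_\bk/h}=|d\theta_\bk|^2+Z_\bk,\qquad
 G_\bk=|d\theta_\bk|^{-2}\sum_{l<p}\bigl(-Z_\bk|d\theta_\bk|^{-2}\bigr)^l .
\]
The operator $G_\bk$ is Hermitian, and $G_{-\bk}$ is its complex conjugate. It is a right inverse of $|d\theta_\bk|^2+Z_\bk$ modulo $\mathcal N$, because the zeroth order coefficient of $Z_\bk$ is $\prec\Xi h$. Put $G_0=0$.

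We seek $h^2W=\sum W_\bk e^{\sqrt{-1}\theta_\bk/h}$, summed over the zero and basic modes. The amplitudes $W_\bk=W_{-\bk}\in\mathcal O(\eta)$ are real functions, and for basic $\bk$ they are supported in the corresponding ball.

On families of functions indexed by modes, let $\mathbf W$ be convolution with $(W_\bk)$ and let $\mathbf G={\rm diag}(G_\bk)$. Let $\iota$ be the inclusion of the zero mode. Put
\[
 \mathbf U=\sum_{l\le p}(-\mathbf{GW})^l\iota,\qquad
 H_{\rm eff}=h^2H+\sum_{l<p}\iota^*\mathbf W(-\mathbf{GW})^l\iota .
\]
The operator $H_{\rm eff}$ is real and symmetric. For $Uv=\sum_\bk e^{\sqrt{-1}\theta_\bk/h}(\mathbf Uv)_\bk$ the sums telescope, and we get
\begin{equation}\label{fesh}
 h^2(H+W)Uv=H_{\rm eff}v+\sum_\bk e^{\sqrt{-1}\theta_\bk/h}N_\bk v,\qquad N_\bk\in\mathcal N .
\end{equation}
There are at most $\Xi$ terms. We shall find the $W_\bk$ and a real symmetric operator $\mathcal S\in\mathcal O(\eta^2)$ of order less than $p$ such that
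\begin{equation}\label{goal}
 \mathcal E:=(1+\mathcal S)H_{\rm eff}(1+\mathcal S)-h^2(H+B)\in\mathcal N .
\end{equation}

\smallskip
\emph{An algebraic identity.}
Work in the ball with index $j$, and take products and norms of covectors with respect to $g(x)$. Let $\pi(k,z)$ be the even part of the Taylor polynomial in $z$, of degree less than $p$, of $(k\cdot k-2\sqrt{-1}\,k\cdot z-z\cdot z)^{-1}$. Let $\mathfrak e(x,z)$ be a real even polynomial of degree less than $p$, with compactly supported coefficients $\prec\Xi a^2$.

We claim that there are real functions $w_k=w_{-k}\prec\Xi a$ for $0<|k|\le3Q$, a function $v\prec\Xi a^2$, and an even polynomial $\mathfrak s\prec\Xi a^2$, such that
\begin{equation}\label{alg}
 \mathfrak e-\sum_kw_k^2\,\pi(\sigma_jk,z)+v-2(z\cdot z)\mathfrak s=0 .
\end{equation}
Their supports lie within $\Lambda^{-1/10}$ of that of $\mathfrak e$, and the frequency is multiplied by at most $\Xi$.

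Let $\mathcal P$ be the space of even polynomials of degree less than $p$, modulo constants and multiples of $z\cdot z$. It is the sum of the spaces of harmonic polynomials of degree $2l$, $0<2l<p$. In $\mathcal P$,
\[
 \pi(k,z)=\sum_l(-4)^l(k\cdot z)^{2l}|k|^{-4l-2}.
\]
Fix a bump function $\vartheta$ supported in $(1,2)$. For a function $Y$ on the unit sphere put
\[
 \mathcal MY=Q^{-d}\sum_{k\in{\bf Z}^d}\vartheta(|k|/Q)^2\,Y(k/|k|)\,\pi(k/Q,z)\in\mathcal P .
\]
Suppose first that the sum is replaced by the integral. The Funk--Hecke formula then shows that $\mathcal M1=0$. It also shows that $\mathcal M$ is a nonzero scalar on the spherical harmonics of each degree $2l$, with inverse bounded by some $\Xi_0\le\Xi$.

The error of the Riemann sum is at most $\Xi_0/Q$, after enlarging $\Xi_0$ independently of $Q$. Take $Q$ comparable to a fixed large power of $\Xi_0$. Then every element of $\mathcal P$ of norm at most $1/Q$ equals $\mathcal M(1+Y)$ for a unique combination $Y$ of these harmonics, and $|Y|\le\frac12$.

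We have $\pi(\sigma_jk,z)=(\sigma_jQ)^{-2}\pi(k/Q,z/\sigma_jQ)$. Hence, with a suitable $\Xi_1\le\Xi$, we can solve \eqref{alg} in $\mathcal P$ by
\[
 w_k=\Xi_1a\,\chi\,Q^{-d/2}\,\vartheta(|k|/Q)\bigl(1+Y(x,k/|k|)\bigr)^{1/2},
\]
where $\chi$ is a cutoff equal to $1$ on the support of $\mathfrak e$. Division by $z\cdot z$ determines $v$ and $\mathfrak s$. The bounds follow from the rules of Section 3, and the claim is proved.

\smallskip
\emph{Iteration.}
Start with $W=0$ and $\mathcal S=0$, so that $\mathcal E\in\mathcal O(\eta^2)$. Suppose that $\mathcal E\in\mathcal O(a^2)+\mathcal N$ with $a\le\eta$. We may take the first summand real, symmetric and of order less than $p$. Split it into symmetric pieces supported in the $p$ balls. By symmetry, the odd part of the symbol of each piece is in $\mathcal O(a^2\Lambda^{-3/4})$.

Apply \eqref{alg} to the even part of each piece, with an index $j$ not used before. Take the $w_k$ as the amplitudes of the basic modes with this index. Add $v$ to $W_0$, and add the symmetric part of $\mathfrak s(x,h\partial)$ to $\mathcal S$.

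In each term of $H_{\rm eff}$ the modes add up to zero, so a new index occurs at least twice if it occurs at all. Therefore $H_{\rm eff}$ changes by the sum over the pieces of $v-\sum_k w_kG_\bk w_k$, plus an element of $\mathcal O(a^2\eta)$. The change of $\mathcal S$ contributes the symbol $-2(z\cdot z)\mathfrak s$, up to $\mathcal O(a^2\Lambda^{-3/4})$.

By \eqref{alg}, the new $\mathcal E$ lies in $\mathcal O(a^2\Lambda^{-3/4})+\mathcal N$. So we may replace $a^2$ by $a^2\Lambda^{-1/2}$ without increasing the constants. After $p$ steps we have \eqref{goal}. The frequency has been multiplied by $p$ equal factors $\Xi$, whose product is again of that form. The supports have grown by at most $p\Lambda^{-1/10}$.

Finally put $1+\mathcal T=U(1+\mathcal S)$ and $f=H_{\rm eff}(1+\mathcal S)u$. By \eqref{goal}, $(1+\mathcal S)f\prec\Xi(A'+\Lambda^{-p/2}A)$. The identity
\[
 f=\sum_{l<p}(-\mathcal S)^l(1+\mathcal S)f+(-\mathcal S)^pf
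\]
gives the same bound for $f$. Now \eqref{fesh} proves the proposition, since the exponentials have frequency $\Xi\Lambda$.
\end{proof}

\section{The first approximate eigenfunction}

Put $q=(d+2)(9C_0+10)$. To an integer $n$ we attach the parameters
\begin{gather*}
 T=\frac{e^{\lambda n}}{\lambda\beta},\quad T^+=e^\lambda T,\quad R=e^{\lambda n/q},\quad N=\lceil R^{d+2}\rceil,\quad P=N^7,\quad p=N^9,\\
 \rho=N^3/T,\quad\Lambda=e^{T/N^8},\quad\varepsilon=e^{-T/R^{2/3}},\quad\delta=R^{-1/8},\quad a_n=2a_0-\delta .
\end{gather*}
A subscript $-$ refers to $n-1$. For large $n$ we have $\log\Lambda\ge p^{C_0}$, $T^C\le e^{R/2}$ and $\Lambda^{CP}e^{CT/R}\le\varepsilon^{-1/2}$, for any fixed $C$.

The remaining constants are fixed in the order $\lambda,\beta,m_0,\ell,t_0,S$. We take $\lambda$ so large that $a_n-a_{n-1}\ge3\delta$ and $\Lambda_-^2\le\Lambda^{1/30}$. We also require that $e^{\lambda/q}/\lambda$ is large compared with the constant of Proposition 3.2. We take $m_0$ large, and in particular $m_0\tau_n\ge1000\,T^+$ outside $E_{n-2}$. From now on constants may depend on everything except $n$ and $S$.

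Let $n_1$ be the largest integer such that the radius of $E_{n_1+2}$ is less than half the injectivity radius of $(M,S^2g_0)$. Then $n_1\ge cS$. Let $n\ge n_1$. The number of $i\in\Gamma$ with $iE_{n+1}\cap E_{n+1}\ne\emptyset$ is at most $Ce^{Cn/S}$. For large $S$ this number is at most $R$, and $M$ is covered by $R$ unit balls. This is all that we need to know about the growth of $\Gamma$.

Put $\Omega=\{t<n+\frac3{10}\}$, and let $\Omega^s$ be its $s$-neighborhood. Proposition 2.1 gives
\begin{equation}\label{levels}
 \Phi_n\le2T\ \text{ on }E_n,\qquad \Phi_n\ge300\,T^+\ \text{ outside }\Omega,\qquad \tau_n\le CT\ \text{ on }E_{n+2}.
\end{equation}
For a function $w$ and $i\in\Gamma$ write $w_i=w\circ i$. The \emph{rows} of $w$ at $x$ are the functions
\[
 \widehat w_i=e^{\Phi_n(ix)-N^4}w_i\qquad(ix\in E_{n+1}),
\]
considered near $x$. The \emph{volume} of a family of rows on a ball is the square root of its Gram determinant in $L^2$ of that ball. The empty family has volume $1$.

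If $|w|\le e^{R-\Phi_n}$, then $(c_i)\mapsto\sum c_i\widehat w_i$ has norm at most $1$ as a map into $L^2(B(x,4\rho))$, since $\Phi_n$ varies by $O(N^3)$ on such balls. In that case each singular value is at least the volume, and omitting rows does not decrease the volume.

A pair of real functions $V\in C^\infty(M)$ and $w\in C_0^\infty(X)$ is an \emph{$n$-th approximation} if the following conditions hold, with all bounds at frequency $\Lambda^2$.
\begin{enumerate}
\item[$(*_1)$] $\supp V\subset K_{a_n}$, $V\prec(2-2^{-n})C_*$ and $\|V\|_{C^{d+1}}\le(2-2^{-n})C_*$.
\item[$(*_2)$] $\supp w\subset E_{n+1/2}$ and $w\prec e^{R-\Phi_n}$.
\item[$(*_3)$] $(L+V)w\prec e^{-100T^+}$.
\item[$(*_4)$] For every $x$, the rows with $ix\in E_n$ have volume at least $e^{-N^6}$ on $B(x,\rho)$.
\end{enumerate}

\begin{prop}
There are $C_*,c>0$, independent of $S$, such that for large $S$ an $n_1$-th approximation exists with $|w(x_*)|\ge c$ at some $x_*\in B(o,1)$.
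\end{prop}

\begin{proof}
Let $n=n_1$ and $\tau=\tau_n$. Take a net of local mesh $\tau^{-4}$ in $E_{n+1}$. At each net point with $r\ge r_*$, take the real and imaginary parts $u$ of the $d$ beams with $V_0=0$. At each other net point, take harmonic functions on a ball of fixed small radius whose $1$-jets form the standard basis, and cut them off.

From each such $u$ subtract the function that Proposition 3.4 assigns to $Lu$. This hardly changes the $1$-jet at the center. For the beams the reason is the factor $e^{-c_0\tau}$. For the other functions, $Lu$ vanishes on a fixed ball about the center, and $m_0$ and $t_0$ are large.

Let $w_0$ be the sum of all the corrected functions, with independent coefficients uniform in $[-1,1]$. Then $f=Lw_0$ is supported in $K_{a_0}$, and
\[
 w_0\prec C\tau^Ce^{-\Phi_n},\qquad f\prec Ce^{-\Phi_n-c\tau}\qquad\text{at frequency }C\tau .
\]
To sum the corrections we have used $\tau\le\tau_Z+d_n(\cdot,Z)$, the inequality $\tau_Z^ke^{-c\tau_Z}\le C^kk!$, and the polynomial volume growth of $E_{n+2}$.

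Put $J=e^{\Phi_n}(w_0,\nabla w_0)$. At each point of $E_{n+1}$, the distribution of $J$ in ${\bf R}^{d+1}$ has density at most $C\tau^C$. The function $|J|$ has Lipschitz constant at most $C\tau^C$. Covering a unit ball by $C(\tau^C/s)^d$ small balls, we see that $\min|J|\le s$ on it with probability at most $C\tau^{C'}s$. Take $s=c\tau^{-C'-1}$ and sum over unit balls. For some choice of the coefficients, we get $|J|\ge c\tau^{-C}$ on all of $E_{n+1}$.

On $E_{n+1}$ define
\[
 b=\frac{f}{w_0^2+|\nabla w_0|^2},\qquad\sigma=\frac{bw_0}2,\qquad
 V=\nabla b\cdot\nabla w_0-bw_0+\Delta\sigma+|\nabla\sigma|^2 .
\]
Since $2\nabla\sigma\cdot\nabla w_0=f-bw_0^2+w_0\nabla b\cdot\nabla w_0$, we have $(L+V)(e^\sigma w_0)=0$. Both $\sigma$ and $V$ are supported in $K_{a_0}$, and both are $\prec Ce^{-c\tau}$ at frequency $C\tau^C$.

Cut off $V$ between $E_{n+1/2}$ and $E_{n+1}$, and regard it as a function on $M$. Cut off $e^\sigma w_0$ between $\Omega$ and $E_{n+1/2}$ to obtain $w$. Then $(*_1)$ and $(*_2)$ hold, and $(*_3)$ follows from \eqref{levels}. In $(*_4)$ there is at most one row. Its norm is at least $T^{-C}e^{-N^4}$, by the lower bound for $J$ and the upper bound for second derivatives. The same two bounds at $o$ give $x_*$.
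\end{proof}

\section{Extension toward infinity}

\begin{prop}
Let $S$ be large and $n>n_1$. Given an $(n-1)$-th approximation $(V,w_-)$, there is an $n$-th approximation $(V+W,w_+)$ such that
\[
 W\prec\Lambda^{3-N}\ \text{ at frequency }\Lambda^2,\qquad |w_+-w_-|\le\Lambda^{-1}e^{-\Phi}\ \text{ on }E_{n-2}.
\]
\end{prop}

We prepare four lemmas. Put $H=L+V$ and $a=a_{n-1}$. Unless another frequency is stated, bounds are at frequency $\mu=\Lambda^{1/20}$. We call a decomposition $Hu=f+f^\sharp$ \emph{admissible} if
\begin{equation}\label{adm}
 \supp f\subset K_{a+\delta},\qquad f\prec T^C\varepsilon^3e^{-\Phi_n},\qquad f^\sharp\prec T^Ce^{-300T^+}e^{-\Phi_n}.
\end{equation}

By $(*_3)$ and \eqref{levels}, $Hw_-\prec e^{-98T}e^{-\Phi_n}$. Apply Proposition 3.4 to this function with $Z=E_{n-1/2}$. Cut the result off at distance between $1$ and $2$ from $Z$, and subtract it from $w_-$. We get a function $w^0$ with an admissible decomposition $Hw^0=f^0+f^{0\sharp}$. All three functions are supported in $E_{n-1/4}$, and
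\begin{equation}\label{old}
 \supp f^0\subset K_a,\qquad f^0\prec e^{-90T}e^{-\Phi_n},\qquad w^0-w_-\prec e^{-90T}e^{-\Phi_n}.
\end{equation}

\begin{lem}
For $x\in\Omega^3\setminus E_{n-1}$ there are real functions $u_1,\dots,u_N\prec Ce^{-\Phi_n}$ with admissible decompositions, all supported in $B(x,3)$, such that
\[
 \Bigl\|\sum c_ku_k\Bigr\|_{L^2(B(x,\rho/2))}\ge e^{-\Phi_n(x)-CN^3}|c|\qquad(c\in{\bf R}^N).
\]
\end{lem}

\begin{proof}
Here $\tau=\tau_n(x)$ is comparable to $T$. Let $V_0$ be the Taylor polynomial of $V$ at $x$ of degree $d$. Let $u$ be the real part of a beam for $V_0$.

If $x\in K_a$, cut $u$ off inside $B(x,\delta/2)$. Then $(L+V_0)u$ is supported in $K_{a+\delta}$ and is $\prec e^{-\Phi_n-c\delta^2T}$.

If $x\notin K_a$, then $V_0=0$. Let $u'$ be the function that Proposition 3.4 assigns to $Lu$, cut off between radii $2$ and $3$. It is $\prec e^{-\Phi_n-cT}$, and $Lu-Hu'$ splits as in \eqref{adm}. In the first case put $u'=0$.

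In both cases it remains to remove $(V-V_0)u$. This function is supported in $K_{a+\delta/2}\cap B(x,\frac12)$, and $|V-V_0|\le C|y|^{d+1}$. Let $\chi_1$ be a cutoff equal to $0$ on $K_{a+\delta/2}$ and to $1$ outside $K_{a+3\delta/4}$. For a small fixed $c_1>0$, the function
\[
 \widetilde\varphi=\varphi+c_1\bigl(|y|^2+\delta^4\chi_1\bigr)
\]
satisfies the assumptions of Proposition 3.1 in the interior of $B(x,1)\cap K_{3a_0}$. Solve $Hv=(V-V_0)u$ there.

With the weight $e^{\Phi_n(x)+\tau\widetilde\varphi}$, the right side is bounded by $C\tau^{-(d+1)/2}$. Hence $v$ has weighted $L^2$ norm at most $C\tau^{-2-d/2}$. Interior estimates at scale $1/\tau$ give
\[
 |v|\le C\tau^{-2}e^{-\Phi_n(x)-\tau\widetilde\varphi}.
\]
Let $\chi_2$ equal $1$ on $K_{a+3\delta/4}\cap B(x,\frac12)$ and be supported in $K_{a+\delta}\cap B(x,\frac34)$. On the support of $d\chi_2$ we have $\widetilde\varphi\ge\varphi+c_1R^{-1/2}$. Therefore $u-u'-\chi_2v$ has an admissible decomposition.

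Do this for $N$ directions $\xi_k$ in a short arc, spaced $c/N$ apart. By \eqref{plane}, on $B(x,\rho/2)$ the resulting functions satisfy
\[
 e^{\Phi_n(x)+\tau d\varphi(x)\cdot y}u_k=\cos\bigl(\tau|d\varphi(x)|\,\xi_k\cdot y\bigr)+O(N^6/T).
\]
The means of the products of these cosines over the ball are $\frac12\delta_{kl}+O(N/\tau\rho)$, and $N/\tau\rho=O(N^{-2})$. So their Gram matrix is diagonally dominant, which proves the lemma.
\end{proof}

Take a partition of unity on $M$ subordinate to coordinate cubes of side about $1/R$, with bounded overlap. Let $\{\chi_Q\}$ be its lift to $X$.

\begin{lem}
There is a function $w\prec\frac12e^{R-\Phi_n}$, supported in $E_{n+1/2}$ and equal to $w^0$ on $E_{n-2}$, with an admissible decomposition $Hw=f+f^\sharp$, such that
\begin{equation}\label{flux}
 \int\chi_Q\,f\,w_i=\int\chi_Q\,f^0w^0_i\qquad\text{for all $Q$ and all }i\ne1 .
\end{equation}
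Moreover, for every $x$ the rows of $w$ with $ix\in\Omega^2$ have volume at least $e^{-2N^6/3}$ on $B(x,\rho)$.
\end{lem}

\begin{proof}
Lift a maximal $\rho/2$-separated subset of $M$ to $X$, and call its points nodes. At a node $x$, declare the rows with $ix\in E_{n-1}$ \emph{active}.

We first pass from radius $\rho_-$ in $(*_4)$ to radius $\rho/2$. This takes $O(\lambda)$ halvings. By Proposition 3.2 and the min-max principle, each singular value $s$ is replaced by a number at least $(s/e)^{C\lambda}$. The errors from $(*_3)$ and \eqref{old} are far smaller than this. So the active rows of $w^0$ have volume at least
\[
 \exp\bigl(-C\lambda N_-^6-2RN^4\bigr)\ge e^{-N^6/4}\qquad\text{on }B(x,\rho/2),
\]
by the choice of $\lambda$.

Divide the nodes in $\Omega^3\setminus E_{n-1}$ into groups of diameter at most $1$, so that every unit ball meets a bounded number of groups. We treat the groups one at a time. Let $w,f$ be the current functions. We add to $w$ a combination $u$ of the functions of Lemma 6.1 at the nodes of the group. Write $Hu=f_u+f_u^\sharp$. On the coefficients we impose
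\begin{equation}\label{lin}
 \int\chi_Q\,f_u\,w_i=\int\chi_Q\,f\,(u\circ i)=0\qquad\text{for all $Q$ and all }i\neq1 .
\end{equation}
These are at most $CR^{d+1}<N/2$ nontrivial linear conditions. The supports of $f_u$ and $u\circ i$ are disjoint for $i\ne1$, so \eqref{lin} preserves \eqref{flux}.

Choose the coefficient vector $c$ uniformly in the unit ball of the subspace defined by \eqref{lin}. Its dimension is at most $T^C$. Then declare active the rows for which $ix$ is a node of the group.

In each orbit of nodes, $u$ changes at most one row. Hence the exterior product of the active rows is an affine function $F(c)$. If no row is newly activated in this orbit, $\sup|F|$ is at least the previous volume.

If a row is newly activated, consider the $N$ functions belonging to its node. Since $N/2+R<N$, some unit combination of them satisfies \eqref{lin} and is orthogonal to the other active rows. By Lemma 6.1, $\sup|F|$ is then at least $e^{-2N^4}$ times the previous volume.

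For an affine map on the unit ball of ${\bf R}^m$, the probability that $|F|\le s\sup|F|$ is at most $Cs\sqrt m$. To see this, compose $F$ with a functional that attains the supremum, and use that a coordinate on the ball has density at most $C\sqrt m$. At most $T^C$ orbits are affected. So some $c$ gives $|F(c)|\ge T^{-C}\sup|F|$ for all of them.

Each row is changed a bounded number of times, and there are at most $R$ rows. At the end the volume at each node is therefore at least $e^{-N^6/2}$. Any ball $B(x,\rho)$ contains the ball of radius $\rho/2$ about a node, and the two normalizations of a row differ by a factor $e^{O(N^3)}$. This gives the volume bound. Finally, $w\prec(2e^{R_-}+T^C)e^{-\Phi_n}$.
\end{proof}

\begin{lem}
There is a real differential operator $D$ of order $P$ on $\Omega^1$, with coefficients $\prec\Lambda^Pe^{\Phi_n}$ at frequency $\Lambda^{1/15}$, such that $(Dw_i)(x)=\delta_{i1}$ whenever $x,ix\in\Omega^1$.
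\end{lem}

\begin{proof}
Fix $x\in\Omega^1$. Let $u=\sum c_i\widehat w_i$, summed over $ix\in\Omega^2$, with $|c|=1$. Then $\|u\|_{4\rho}\le1$, $\|u\|_\rho\ge e^{-N^6}$ and $Hu\prec\varepsilon$. Proposition 3.2 gives
\[
 \|u\|_s\ge\Lambda^{-CN^6},\qquad\|u\|_{2s}\le e^{CN^6}\|u\|_s\qquad(\Lambda^{-1}\le s\le\rho),
\]
because $\varepsilon$ is much smaller than $\Lambda^{-CN^6}$.

Now normalize $u$ to have root mean square $1$ on $B(x,1/\mu)$. Then $u\prec C$ at frequency $C\mu$ on the ball of half that radius. On $B(x,P^{-2}/\mu)$ the root mean square of $u$ is at least $\exp(-CN^6\log P)$. There $u$ differs from its Taylor polynomial of degree $P$ by at most $(C/P)^P$. Hence the vector $(\mu^{-|\alpha|}\partial^\alpha u(x))_{|\alpha|\le P}$ has length at least $e^{-P}$.

Choose a basis of the span of the rows that is orthonormal for the mean on $B(x,1/\mu)$. Let $J$ be the matrix of its scaled jets. Then $J\prec e^{P^2}$ at frequency $C\mu$. Its least singular value is at least $e^{-P}/2$ on $B(x,e^{-2P^2}/\mu)$. On this ball the left inverse $(J^{\mathsf T}J)^{-1}J^{\mathsf T}$ is $\prec e^{CP^2}$ at frequency $\mu e^{CP^2}$.

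Returning to the basis of rows costs a constant matrix of norm at most $\Lambda^{CN^6}$. This gives $D$ near $x$. The required identities are linear in $D$, so a partition of unity completes the proof.
\end{proof}

\begin{lem}
There is a real symmetric differential operator $B$ on $M$, of order at most $2P+1$ and supported in $K_{a+2\delta}$, such that at frequency $\Lambda^{1/10}$ its coefficients are $\prec\varepsilon$ and
\[
 (H-B)w\prec e^{-200T^+}.
\]
\end{lem}

\begin{proof}
For $i,j\in\Gamma$, let $\chi^{ij}$ be the sum of those $\chi_Q$ for which both $iQ$ and $jQ$ meet $\Omega$. Put $F_{ij}=\chi^{ij}f_iw_j$. We shall construct vector fields $Y_{ij}=-Y_{ji}$, equivariant under $\Gamma$ and supported in $K_{a+2\delta}\cap i^{-1}\Omega^1\cap j^{-1}\Omega^1$, such that
\begin{equation}\label{Y}
 Y_{ij}\prec\varepsilon^2e^{-\Phi_n\circ i-\Phi_n\circ j},\qquad F_{ij}-F_{ji}-\dv Y_{ij}\prec e^{-250T^+}.
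\end{equation}
The last function will be supported in $i^{-1}E_n\cap j^{-1}E_n$. It suffices to treat the pairs $(1,j)$ with $j\ne1$, and then to translate and antisymmetrize.

A function of integral zero supported in a cube is the divergence of a field supported in a slightly larger cube. One obtains the field by integrating in one variable after another. This preserves Gevrey bounds with constant $A$.

The function $F_{1j}-F_{j1}$ is a sum of pieces $\chi_Q(fw_j-f_jw)$. Let $m_Q$ be the integral of such a piece, and let $b_Q$ be a bump of integral $1$ in $Q$. The piece minus $m_Qb_Q$ is a divergence. The field obeys the first bound of \eqref{Y} with room to spare, because the weights vary by a factor at most $e^{CT/R}$ on $Q$.

It remains to treat $\sum m_Qb_Q$. By \eqref{flux},
\[
 m_Q=\int\chi_Q\bigl(f^0w^0_j-f^0_jw^0\bigr).
\]
Thus $|m_Q|\le e^{-80T}$ by \eqref{old}. Also $m_Q=0$ unless $Q$ meets both $K_a$ and $Z=E_{n-1/4}\cap j^{-1}E_{n-1/4}$.

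Let $U$ be a component of the open $1$-neighborhood of $Z$. Since $V$ is $\Gamma$-invariant, $w^0_jHw^0-w^0Hw^0_j$ is the divergence of a field supported in $Z$. Hence
\[
 \Bigl|\sum_{Q\subset U}m_Q\Bigr|=\Bigl|\int_U\bigl(f^{0\sharp}w^0_j-f^{0\sharp}_jw^0\bigr)\Bigr|\le e^{-260T^+}.
\]
Join each cube in $U$ with $m_Q\ne0$ to a fixed one by a chain of overlapping cubes. The chain can be taken along a path in $K_a$ that stays within distance $2$ of $Z$. It then lies in $K_{a+\delta}\cap E_n\cap j^{-1}E_n$, and it has at most $R^C$ members.

The difference of two consecutive bumps is a divergence, so we can move all the masses $m_Q$ to the fixed cube. The field used is $\prec e^{-70T}$, which is enough by \eqref{levels}. What is left is the total mass estimated above. This proves \eqref{Y}.

Let $D_i$ be the pull-back of $D$ by $i$, and define
\begin{gather*}
 C_{ij}=\tfrac12(F_{ij}+F_{ji})+Y_{ij}\cdot\nabla+\tfrac12\dv Y_{ij},\\
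 B=\sum_i\bigl(\chi^{ii}f_iD_i+D_i^*\chi^{ii}f_i\bigr)-\sum_{i,j}D_i^*C_{ij}D_j .
\end{gather*}
This operator is $\Gamma$-invariant. It is symmetric because $C_{ij}^*=C_{ji}$. In its coefficients the exponential weights cancel, so they are $\prec\Lambda^{CP}\varepsilon^2\le\varepsilon$.

On $\Omega$ we have $\chi^{11}=1$ and $\chi^{i1}=\chi^{ii}$. Lemma 6.3 therefore gives
\[
 Bw=f+\tfrac12\sum_iD_i^*\bigl(F_{i1}-F_{1i}-\dv Y_{i1}\bigr)\qquad\text{on }\Omega .
\]
The bound for $(H-B)w$ on $\Omega$ now follows from \eqref{levels}, \eqref{adm} and \eqref{Y}. Outside $\Omega$, both $Hw$ and $Bw$ are $\prec e^{-\Phi_n}\le e^{-300T^+}$.
\end{proof}

\begin{proof}[Proof of Proposition $6.1$]
Apply Proposition 4.1 to $-B$ with $\eta=\Lambda^{-N}$, and put $w_+=w+\mathcal Tw$. The potential $W$ is supported in $K_{a+3\delta}\subset K_{a_n}$ and has the stated bound, so $(*_1)$ holds.

We have $\mathcal Tw\prec\Lambda^{1-N}e^{R-\Phi_n}$. This gives $(*_2)$ and, with \eqref{old}, the bound for $w_+-w_-$. It also gives $(*_4)$ by Lemma 6.2, since $\Lambda^{-1}$ is much smaller than $e^{-N^6}$. Finally,
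\[
 (H+W)w_+\prec\Lambda^3\bigl(e^{-200T^+}+e^{R-NT/2}\bigr)\le e^{-100T^+},
\]
which is $(*_3)$.
\end{proof}

\begin{proof}[Proof of Theorem $1.1$]
Fix a large $S$. Propositions 5.1 and 6.1 give an $n$-th approximation for every $n\ge n_1$. The increments of the potential have $C^k$ norm at most $C_k\Lambda^{3+2k-N}$. So the potentials converge in $C^\infty(M)$ to some $V$.

The functions converge locally uniformly to a weak, hence smooth, solution $w$ of $(L+V)w=0$. For $n>n_1$, comparison with the $(n+1)$-th approximation gives
\[
 |w|\le\bigl(\exp(e^{\lambda(n+1)/q})+1\bigr)e^{-\Phi}\le e^{-\Phi/2}\qquad\text{on }E_n\setminus E_{n-1}.
\]
This is the decay in \eqref{main}.

Also $|w(x_*)|\ge c/2$, with $c$ independent of $S$. The other points of the orbit of $x_*$ lie outside $E_{n_1}$, and at most $e^{\lambda n/q}$ of them lie in $E_n$. So the sum in \eqref{main} tends to $0$ as $S\to\infty$. Replacing $(g,V)$ by $(S^{-2}g,S^2V)$ completes the proof.
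\end{proof}

\begin{proof}[Proof of Theorem $1.2$]
Let $\lambda_0$ be the lowest eigenvalue of $L+V$ on $M$, with eigenfunction $\phi_0>0$. Integration by parts gives
\[
 0=\int_X\phi_0^2\,|\nabla(w/\phi_0)|^2+\lambda_0\int_Xw^2 .
\]
Since $X$ has infinite volume, $w/\phi_0$ is not constant. Hence $\lambda_0<0$.

For the equation $(L+V)\phi=-\phi^{(d+2)/(d-2)}$ on $M$, a small multiple of $\phi_0$ is then a subsolution, and a large constant is a supersolution. So there is a smooth solution $\phi>0$. With $\widetilde g=\phi^{4/(d-2)}g$ and $u=w/\phi$, we have
\[
 -\Delta_{\widetilde g}u=\phi^{-2d/(d-2)}(\phi Lw-wL\phi)=u .
\]
The function $u$ also satisfies \eqref{main}, and $\sum_i|u_i|$ converges locally uniformly and is bounded.

Let $\Gamma'$ be a subgroup of $\Gamma$. For each coset $i\Gamma'$, the sum $u^{(i)}=\sum_{j\in i\Gamma'}u_j$ solves the same equation on $\Gamma'\backslash X$. It is bounded and integrable, hence square integrable. The matrix $\bigl(u^{(i)}(k^{-1}x_*)\bigr)$, indexed by cosets, is strictly diagonally dominant by \eqref{main}. So the $u^{(i)}$ are linearly independent, which proves (1).

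For a unitary representation $\varrho$ of $\Gamma$, the map $v\mapsto\sum_ju_j\,\varrho(j)^{-1}v$ produces eigensections of the associated flat bundle. Evaluation at $x_*$ shows that it is injective, which proves (2).
\end{proof}

\section{Remarks}

The assumption $d\ge3$ cannot be dropped, since the Laplacian of a smooth periodic metric on ${\bf R}^2$ has no eigenvalues \cite{Mo}. The decay in \eqref{main} is optimal up to the constants. Indeed, iterating the three-ball inequality along a geodesic shows that a nonzero bounded solution has norm at least $\exp(-Ce^{Cr(x)})$ on $B(x,1)$.

For the torus, Theorem 1.1 is incompatible with \cite[Conjecture 6.13]{Ku}. It is consistent with Friedlander's theorem \cite{Fr}. Lemma 6.2 uses that $\Gamma$ acts freely, and near the mirror of a reflection the conditions \eqref{lin} would have to be supplemented by quadratic ones.

Our theorems apply to every manifold of dimension at least three that admits negative curvature, but we do not control the curvature of the metrics obtained. Whether a negatively curved metric on a closed manifold can have an eigenvalue on the universal covering is not decided here.

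\begin{thebibliography}{99}
\bibitem{Al} S. Alinhac, \emph{Non-unicit\'e du probl\`eme de Cauchy}, Ann. of Math. 117 (1983).
\bibitem{CS} M. Camar-Eddine and P. Seppecher, \emph{Closure of the set of diffusion functionals with respect to the Mosco-convergence}, Math. Models Methods Appl. Sci. 12 (2002).
\bibitem{CdV} Y. Colin de Verdi\`ere, \emph{Sur la multiplicit\'e de la premi\`ere valeur propre non nulle du Laplacien}, Comment. Math. Helv. 61 (1986).
\bibitem{DG} H. Donnelly and N. Garofalo, \emph{Riemannian manifolds whose Laplacians have purely continuous spectrum}, Math. Ann. 293 (1992).
\bibitem{Fi} N. Filonov, \emph{Second-order elliptic equation of divergence form having a compactly supported solution}, J. Math. Sci. 106 (2001).
\bibitem{Fr} L. Friedlander, \emph{On the spectrum of a class of second order periodic elliptic differential operators}, Comm. Math. Phys. 229 (2002).
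\bibitem{GL} N. Garofalo and F.-H. Lin, \emph{Monotonicity properties of variational integrals, $A_p$ weights and unique continuation}, Indiana Univ. Math. J. 35 (1986).
\bibitem{H} L. H\"ormander, \emph{Linear Partial Differential Operators}, Springer, 1963.
\bibitem{KOS} T. Kobayashi, K. Ono and T. Sunada, \emph{Periodic Schr\"odinger operators on a manifold}, Forum Math. 1 (1989).
\bibitem{KU} K. Krupchyk and G. Uhlmann, \emph{Absolute continuity of the periodic Schr\"odinger operator in transversal geometry}, arXiv:1312.2989.
\bibitem{KLP} S. Krymskii, A. Logunov and F. Pagano, \emph{Eigenfunctions with double exponential rate of localization}, arXiv:2501.15354.
\bibitem{Ku} P. Kuchment, \emph{An overview of periodic elliptic operators}, Bull. Amer. Math. Soc. 53 (2016), 343--414.
\bibitem{K} H. Kumura, \emph{The radial curvature of an end that makes eigenvalues vanish in the essential spectrum II}, arXiv:0905.1451.
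\bibitem{LR} G. Lebeau and L. Robbiano, \emph{Contr\^ole exact de l'\'equation de la chaleur}, Comm. Partial Differential Equations 20 (1995).
\bibitem{LM} J.-L. Lions and E. Magenes, \emph{Non-Homogeneous Boundary Value Problems and Applications III}, Springer, 1973.
\bibitem{Mo} A. Morame, \emph{Absence of singular spectrum for a perturbation of a two-dimensional Laplace--Beltrami operator with periodic electromagnetic potential}, J. Phys. A 31 (1998).
\bibitem{Na} A. Nachmias, \emph{Regular hyperbolic tilings have no $\ell^2$ eigenfunctions}, arXiv:2609.11857.
\bibitem{N} J. Nash, \emph{$C^1$ isometric imbeddings}, Ann. of Math. 60 (1954).
\bibitem{Sj} J. Sj\"ostrand, \emph{Singularit\'es analytiques microlocales}, Ast\'erisque 95 (1982).
\bibitem{T} L. E. Thomas, \emph{Time dependent approach to scattering from impurities in a crystal}, Comm. Math. Phys. 33 (1973).
\bibitem{Gen} \emph{Absence of flat bands for generic periodic tensors}, preprint, arXiv:2612.10563.
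\end{thebibliography}

\end{document}
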